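\documentclass{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem*{theorem*}{Theorem}
\newcommand\pa{\partial}
\newcommand\ddb{i\partial\bar\partial}
\newcommand\eps{\varepsilon}
\newcommand\Ric{\operatorname{Ric}}
\newcommand\Rm{\operatorname{Rm}}
\newcommand\dist{\operatorname{dist}}
\newcommand\TN{\mathrm{TN}}
\newcommand\sh{\mathrm{sh}}
\newcommand\hyp{\mathrm{hyp}}
\newcommand\gr{\mathrm{gr}}
\newcommand\inn{\mathrm{in}}
\newcommand\bbC{\mathbb C}
\newcommand\bbR{\mathbb R}
\newcommand\cB{\mathcal B}
\newcommand\cD{\mathcal D}
\newcommand\cG{\mathcal G}
\newcommand\cL{\mathcal L}
\newcommand\cN{\mathcal N}
\newcommand\cR{\mathcal R}
\newcommand\cX{\mathcal X}
\newcommand\cY{\mathcal Y}

\begin{document}
\title[Adiabatic metrics on Lefschetz fibrations]
{Taub--NUT bubbles and the adiabatic limit of constant scalar curvature
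metrics on a Lefschetz fibration}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the asymptotic geometry, on the whole of the total space, of the
constant scalar curvature K\"ahler metrics in the adiabatic classes of a
holomorphic Lefschetz fibration with stable fibers. Let $r$ be the area of the
base. Down to distance of order $r^{-1/2}$ from the critical values, the metric
is within $O(1/\log r)$ of the one assembled from the hyperbolic fiber metrics.
At each node a Taub--NUT space bubbles off. The Ricci curvature stays bounded,
while the maximum of the full curvature is asymptotic to
$2\sqrt6\,\pi^{-2}(\log r)^2.$ This carries Fine's construction across singular
fibers and is a counterpart, for fibers of higher genus, of the theorem of Gross
and Wilson on elliptic K3 surfaces.
\end{abstract}

\maketitle

\section*{Introduction}

Fine \cite{F1} constructed K\"ahler metrics of constant scalar curvature (cscK
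metrics) on complex surfaces which submerse onto a curve with fibers of genus at
least two. The base is made large, and the metrics are then nearly hyperbolic on
the fibers. Few surfaces admit such a submersion, whereas every projective
surface becomes a Lefschetz fibration after blowing up finitely many points.
Melrose and Zhu \cite{MZ1}, following discussions with Singer, name the
extension of Fine's work to this case as the motivation for their analysis of the
hyperbolic metrics near a nodal fiber. That extension is carried out here. The
main point is to find what replaces the hyperbolic metrics at a node, where they
develop cusps and so cannot approximate a smooth metric on the total space.

Throughout,
\[
\psi:X\longrightarrow B
\]
is a holomorphic map from a compact connected complex surface onto a compact
Riemann surface, with connected fibers of genus $g\ge2.$ We assume that the
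critical points are non-degenerate, that their set $\cN$ is not empty, and that
every fiber is a stable curve. The base may have any genus, and a fiber may be
reducible and have several nodes. Put $\cD=\psi(\cN).$ The adiabatic classes are
\[
\kappa_r=2\pi c_1(K_{X/B})+r[X_t],\qquad r\gg1,
\]
where $[X_t]$ is dual to a fiber.

The hyperbolic metrics on the regular fibers have area $A=2\pi(2g-2).$ They
define a Hermitian metric on $K_{X/B}$ over $B\setminus\cD,$ whose curvature form
$\Theta$ restricts to the hyperbolic area form on each fiber. By Wolpert
\cite{W1,W2}, $\alpha=(2A)^{-1}\psi_*\Theta^2$ is a positive multiple of the
pull-back of the Weil--Petersson form, and its integral is
$\bar\alpha=2\pi^2K_{X/B}^2/A.$ The moduli map is not constant, so $\alpha>0$
almost everywhere. We shall see that $B$ carries a continuous metric of area one
satisfying
\begin{equation}\label{base}
\Ric\omega_B=\alpha+\lambda\omega_B,\qquad
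\lambda=2\pi\chi(B)-\bar\alpha=-\frac{\pi K_X^2}{2g-2}.
\end{equation}
Omitting pull-backs from the notation, define the \emph{semi-hyperbolic form}
and the small parameter
\[
\omega_{\sh}=\Theta+r\omega_B,\qquad \eps=\frac{2\pi}{\log r}.
\]

\begin{theorem*}
For large $r$ the class $\kappa_r$ contains a unique cscK form $\omega_r.$ The
corresponding metrics $g_r$ behave as follows when $r\to\infty,$ with constants
independent of $r.$
\begin{enumerate}
\item Over $\{\dist(\cdot,\cD)\ge Cr^{-1/2}\}$ the form $\omega_{\sh}$ is
K\"ahler and, with respect to it,
\[
|\nabla^k(\omega_r-\omega_{\sh})|\le C_k\,\eps\quad\text{for all }k\ge0.
\]
The Gromov--Hausdorff limit of $(X,r^{-1}g_r)$ is $(B,\omega_B).$
\item If $q$ is a regular point of a singular fiber $X_0,$ then $(X,g_r,q)$
converges smoothly to $\Sigma\times\bbC,$ where $\Sigma$ is the component of
$X_0\setminus\cN$ through $q$ with its complete hyperbolic metric.
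\item If $p$ is a node, then $(X,\eps^{-2}g_r,p)$ converges smoothly to the
Taub--NUT space whose circles have length $2\pi$ at infinity.
\item With $|\Rm|^2=R_{ijkl}R^{ijkl},$ and for every $\delta>0,$
\[
\max_X|\Ric(g_r)|\le C,\qquad
\max_X|\Rm(g_r)|=\frac{2\sqrt6}{\pi^2}(\log r)^2
+O\big((\log r)^{1+\delta}\big).
\]
\end{enumerate}
\end{theorem*}

Thus the short geodesic on the fiber over $t$ follows the hyperbolic law
$2\pi^2/\log|t|^{-1}$ until $|t|\approx r^{-1/2}.$ The length it has reached
there, $4\pi^2/\log r,$ is the circumference of the gravitational instanton which
closes up the cusps. The theorem is deduced from a single estimate,
Proposition~\ref{P:main}, which compares $g_r$ with a grafted metric at every
point of $X$ and to every order.

The difficulty in the proof is one of scales. In Fine's setting the error can be
made smaller than any power of $r^{-1},$ which compensates for the polynomial
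growth of the inverse of the linearized operator. Here the error is of size
$1/\log r,$ so no power of $r$ may be lost. We therefore estimate $\ddb\varphi$
rather than the potential $\varphi,$ and measure errors in the dual of an energy
norm. The troublesome terms along the base can then be evaluated by integrating
closed forms over the fibers. There is one further mode at each node, which
slides the instanton along the neck by a distance that may be comparable to its
size. This mode is treated non-linearly.

The model at a node is set up in \S\ref{S:model} and grafted to the
semi-hyperbolic metric in \S\ref{S:graft}. The linearized operator is inverted
uniformly in \S\ref{S:bounds}, and the error is estimated in \S\ref{S:error}.
The equation is solved, and the Theorem proved, in \S\ref{S:solve}.

For submersions, Fine's construction was generalized in \cite{F2,DS}. When there
are singular fibers, existence of cscK metrics can in many cases be deduced from
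the theorem of Chen and Cheng \cite{CC}; see Jian, Shi and Song \cite{JSS},
Hattori \cite{Hat} and, for Lefschetz pencils, Sj\"ostr\"om Dyrefelt \cite{SD}.
Those arguments do not describe the metrics, although convergence to a twisted
cscK metric on the base is anticipated in \cite{JSS}. Existence is a by-product
here, and the contribution of this paper is the description (1)--(4). Its closest
relatives concern Ricci-flat metrics: the work of Gross and Wilson \cite{GW} and
of Chen, Viaclovsky and Zhang \cite{CVZ} on elliptic K3 surfaces, and that of Li
\cite{Li} on K3-fibered threefolds. Taub--NUT space appears in the neck regions
constructed by Mandel \cite{Man} for a different problem, the degeneration of
negative K\"ahler--Einstein surfaces. What we use about hyperbolic metrics goes
back to \cite{Mas,W2,OW,MZ1,MZ2}. Weighted estimates like Lemma~\ref{L:TN} are
familiar from \cite{BM}, and the use of geometric parameters to complete a
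weighted space is the deficiency space method, as in \cite{MPU}.

\section{The Taub--NUT model}\label{S:model}

For a complex coordinate $\xi$ put $dA_\xi=\frac i2d\xi\wedge d\bar\xi.$ On a
K\"ahler surface define $\Delta$ and $S$ by
$(\Delta u)\omega^2=2\ddb u\wedge\omega$ and $S\omega^2=2\Ric\omega\wedge\omega.$
These are half of the non-positive Riemannian Laplacian and half of the scalar
curvature. From now on $\chi:\bbR\to[0,1]$ is a smooth function equal to $1$ on
$(-\infty,1]$ and to $0$ on $[2,\infty).$ Constants, including those implied by
$\lesssim,$ are independent of $r$ and of the parameter $\ell$ below.

For $\ell>0$ define smooth functions $\tau,$ $y$ and $\rho$ on $\bbC^2$ by
\[
\tau=e^{\pi/\ell}zw,\qquad
|z|^2=e^{(2y-\pi)/\ell}(\rho+y),\qquad |w|^2=e^{(-2y-\pi)/\ell}(\rho-y).
\]
Then $\rho^2=y^2+|\tau|^2,$ and $(y,\tau):\bbC^2\to\bbR^3$ is the quotient by the
circle action $(e^{i\theta}z,e^{-i\theta}w).$ The pluriharmonic functions
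$s_+=\frac\pi2+\ell\log|z|$ and $s_-=-\frac\pi2-\ell\log|w|$ satisfy
\begin{equation}\label{spm}
s_\pm=y\pm\tfrac\ell2\log(\rho\pm y).
\end{equation}
By LeBrun \cite{LeB}, $\omega_{\TN}=\ddb(\frac12|\tau|^2+y^2+\ell\rho)$ is the
K\"ahler form of the Ricci-flat Taub--NUT metric
\[
V(dy^2+|d\tau|^2)+V^{-1}\vartheta^2,\qquad V=1+\frac\ell{2\rho},
\]
where $\vartheta$ is a connection form of period $2\pi\ell.$ It is isometric to
$\ell^2$ times the metric with $\ell=1,$ the coordinates $(y,\tau)$ being scaled
by $\ell.$ On invariant functions $2\Delta_{\TN}=V^{-1}\Delta_{\bbR^3},$ and
\begin{equation}\label{TNfacts}
\omega_{\TN}^2=2\ell^2dA_{\log z}\wedge dA_\tau,\qquad
|\Rm|^2=\frac{6\ell^2}{(\rho+\ell/2)^6}.
\end{equation}
The vector field $Y=\nabla y$ generates the holomorphic flow
$T_c(z,w)=(e^{c/\ell}z,e^{-c/\ell}w),$ which fixes $\tau$ and translates $s_\pm$
by $c.$

The natural length scale is $\sigma=\ell+\rho.$ For a tensor $T$ we write
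$T=O(v)$ if $|\nabla^jT|\le C_j\sigma^{-j}v$ for all $j.$ For instance $y,$
$\tau$ and $\rho$ are $O(\sigma),$ while
\[
V^{-1}=1+O(\ell/\sigma),\qquad \nabla^2y=O(\ell/\sigma^2),\qquad
\Rm=O(\ell/\sigma^3).
\]
Let $\|T\|_{k;\gamma}$ be the supremum over $q$ of $\sigma(q)^{-\gamma}$ times
the $C^{k,1/2}$ norm of $T$ at scale $\sigma(q).$ The latter is computed after
pulling back by the exponential map to a ball whose radius is a small multiple of
$\sigma(q).$ Thus $\|T\|_{k;\gamma}$ dominates $\sigma^{j-\gamma}|\nabla^jT|$ for
$j\le k.$ Interior Schauder estimates hold uniformly on these balls.

The hyperbolic collar has potential $h(s_+),$ where $h(s)=-2\log\cos s.$ We
combine it with Taub--NUT by setting
\[
\Phi=\tfrac12|\tau|^2+h(y)+\ell\rho,\qquad \omega_\Phi=\ddb\Phi .
\]
Since $h(y)-y^2$ vanishes to fourth order, on $\{\rho\le\frac12\}$ we have
\begin{equation}\label{moment}
Y\Phi=2y+V^{-1}(h'(y)-2y)=2y+O(\sigma^3).
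\end{equation}

\begin{lemma}\label{L:model}
For small $\ell$ the form $\omega_\Phi$ is K\"ahler on $\{\rho\le\frac12\}$ and
uniformly equivalent to $\omega_{\TN}.$ Moreover
$\omega_\Phi=\omega_{\TN}+O(\sigma^2),$ and
\begin{gather*}
\omega_\Phi^2=\big(e^{h(y)}+O(\ell\sigma)\big)\omega_{\TN}^2,\\
\Delta_\Phi\big(\tfrac12|\tau|^2\big)=1+O(\ell/\sigma),\qquad
\Delta_\Phi\big(h(y)+\tfrac12\ell\rho\big)=1+O(\ell\sigma).
\end{gather*}
\end{lemma}

\begin{proof}
Differentiating $h(y)-y^2$ gives
\[
\omega_\Phi=\omega_{\TN}+2\tan^2y\;i\pa y\wedge\bar\pa y+O(\ell\sigma),
\]
which proves the first assertions. Note that
$\Delta_{\TN}(y^2+\frac12\ell\rho)=1.$ The three displayed formulas follow at
once where $\rho\le2\ell,$ since $\sigma$ is comparable to $\ell$ there. Where
$\rho\ge\ell,$ write $\omega_{\TN}=n+VdA_\tau$ with
$n=2V\,i\pa y\wedge\bar\pa y.$ Both summands have rank one, and
\[
\omega_\Phi=\sec^2y\;n+VdA_\tau+O(\ell\sigma).
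\]
This gives the first two formulas. For the third,
$\ddb(h(y)+\frac12\ell\rho)=\sec^2y\;n+n'+O(\ell\sigma),$ where
$n'=\ddb(y^2+\frac12\ell\rho)-n.$ The form $n'$ is $O(\ell/\sigma)$ and is
trace-free for $\omega_{\TN},$ so its trace for $\omega_\Phi$ is $O(\ell\sigma).$
\end{proof}

\begin{lemma}\label{L:TN}
Let $0<\delta<1.$ For compactly supported functions $u$ on Taub--NUT space,
\[
\|u/\sigma\|_{L^2}\lesssim\|\nabla u\|_{L^2},\qquad
\|u\|_{k+2;-\delta}\lesssim\|\Delta_{\TN}u\|_{k;-2-\delta}.
\]
There is also an affine function $a(y,\tau),$ depending linearly on $u,$ with
\[
\|u-a\|_{k+2;2-\delta}\lesssim\|\Delta_{\TN}u\|_{k;-\delta}.
\]
\end{lemma}

\begin{proof}
By scaling we may take $\ell=1.$ By the Schauder estimates it suffices to bound
the weighted suprema of $u$ and $u-a.$ Direct computation gives
$-2\Delta_{\TN}\sigma^{-\delta}\ge\delta(1-\delta)\sigma^{-2-\delta}.$ This
positive supersolution yields the Hardy inequality and, by the maximum principle,
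the second estimate.

For the last estimate suppose $|\Delta_{\TN}u|\le\sigma^{-\delta}.$ Write
$u=u_0+u_1,$ where $u_0$ is the average over the circle action. Then $u_0$ is the
Newtonian potential on $\bbR^3$ of a compactly supported function bounded by
$C(1+\rho^{-1})\sigma^{-\delta}.$ Sources at $|\mathbf x'|\le1$ contribute a
bounded function. For $|\mathbf x'|\ge1,$ subtract from the kernel
$|\mathbf x-\mathbf x'|^{-1}$ its Taylor polynomial of degree one at
$\mathbf x=0;$ this defines $a.$ The remaining kernel is at most
$C|\mathbf x|^2|\mathbf x'|^{-3}$ if $|\mathbf x'|\ge2|\mathbf x|,$ and at most
$C(|\mathbf x-\mathbf x'|^{-1}+|\mathbf x||\mathbf x'|^{-2})$ otherwise.
Integration gives $|u_0-a|\lesssim\sigma^{2-\delta}.$

The function $u_1$ has mean zero on the orbits, which have length at most $2\pi.$
Let $\zeta=\exp(-\frac12|\mathbf x-\mathbf x_0|),$ so that
$|\nabla\zeta|\le\frac12\zeta.$ Wirtinger's inequality gives
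\[
\|\zeta u_1\|_{L^2}^2\le\|\nabla(\zeta u_1)\|_{L^2}^2
\le\tfrac14\|\zeta u_1\|_{L^2}^2
+2\|\zeta u_1\|_{L^2}\|\zeta\Delta_{\TN}u_1\|_{L^2}.
\]
Hence $\|\zeta u_1\|_{L^2}\lesssim\sigma(\mathbf x_0)^{-\delta}$ for every
$\mathbf x_0.$ Elliptic estimates on unit balls now give
$|u_1|\lesssim\sigma^{-\delta}.$
\end{proof}

\section{Global grafting}\label{S:graft}

A Hermitian metric on $K_{X/B}^{-1}$ is written as a fiber area form $e^PdA_\xi,$
where $\xi$ is a fiber coordinate. The difference of two such weights $P$ is a
function, and for a smooth metric $\ddb P$ represents $2\pi c_1(K_{X/B}).$ The
hyperbolic weight is denoted $P_{\hyp},$ so $\Theta=\ddb P_{\hyp}.$

Let $t$ be a coordinate centered at a critical value and put $L=\log|t|^{-1}.$ At
each node $p$ of $X_0$ choose coordinates with $zw=\nu_pt,$ $\nu_p>0,$ in which
the hyperbolic metrics on the two branches are $|dz|^2/(|z|\log|z|)^2$ and
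$|dw|^2/(|w|\log|w|)^2.$ Such coordinates are obtained from any Morse coordinates
on multiplying $z$ and $w$ by constants and by $e^{\pm(f_1(z)-f_2(w))},$ for
suitable holomorphic $f_1,f_2;$ compare \cite{MZ2}. Put
\[
x=-\log\max(|z|,|w|),\qquad L_p=-\log|zw|=L-\log\nu_p.
\]
Fix $x_0>1$ so large that the coordinates are defined for $x>x_0/2,$ and work
over a sufficiently small disc in $t.$ The sets $\{x>x_0\}$ are the \emph{necks},
and on them weights are written with respect to $\log z.$ On the rest of $X,$ the
\emph{thick part}, we set $x=x_0.$

At a point $q$ of a neck with $|z|\ge|w|$ and $z\ne0$ we use the \emph{standard
fiber coordinate}
\[
\xi=(\log z-\log z(q))/x(q),\qquad |\xi|<\tfrac1{10},
\]
and symmetrically if $|w|\ge|z|.$ This chart covers its image at most $Cx(q)$
times. In the thick part $\xi$ is taken from a fixed finite holomorphic atlas.

Choose a weight $P_0$ which is smooth near the thick part, restricts to the
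hyperbolic weight on $X_0,$ and equals $-2\log x$ on the necks. With
$\Gamma(u)=2\log(\pi u/\sin\pi u),$ the grafted weight is
\begin{equation}\label{Pgr}
P_{\gr}=P_0+\big(1-\chi(x-x_0+1)\big)\Gamma(x/L_p).
\end{equation}
For $x\ge x_0+1$ this is $2\log\big(\pi/(L_p\sin(\pi x/L_p))\big),$ the weight of
the plumbing metric, which is smooth and has curvature $-1.$ We need only the
leading order of the expansions in \cite{OW,MZ1,MZ2}, and we include the short
proof.

\begin{lemma}\label{L:hyp}
With all derivatives in $\xi$ and $\log t,$
\[
P_{\hyp}-P_{\gr}=O(L^{-2}),\qquad t\pa_t(P_{\hyp}-P_{\gr})=O(L^{-3}).
\]
In the same sense $\Theta^2=O(L^{-2})|t|^{-2}\,\Theta\wedge dA_t$ and
$\alpha=O(L^{-3})|t|^{-2}dA_t.$
\end{lemma}

\begin{proof}
In the standard charts $P_{\gr}$ is bounded with all derivatives. Since $\Gamma$
vanishes to second order, derivatives of $P_{\gr}$ of order $j\ge1$ in $\log t$
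are $O(x^2L^{-2-j}).$ The Gauss curvature $K$ of $P_{\gr}$ is $-1$ for
$x\ge x_0+1,$ so $K+1=O(L^{-2})$ and $t\pa_tK=O(L^{-3}).$ The function
$f=P_{\hyp}-P_{\gr}$ satisfies $\Delta_{\gr}f=e^f+K$ on each fiber, where
$\Delta_{\gr}$ is half of the fiber Laplacian. By the maximum principle and
Schauder estimates, $f$ and its fiber derivatives are $O(L^{-2}).$

Lift $t\pa_t$ to a vector field $D$ as follows. On the necks take
$\chi_*w\pa_w+(1-\chi_*)z\pa_z,$ with $\chi_*=\chi(-3\log|z|/L_p).$ On the thick
part take $t$ times a smooth lift of $\pa_t.$ In the standard charts $D-t\pa_t$
is vertical with coefficients $O(L^{-1}).$ So $[D,\Delta_{\gr}]$ is a fiberwise
operator with coefficients $O(L^{-1}),$ and $(\Delta_{\gr}-e^f)Df=O(L^{-3}).$ The
maximum principle and Schauder estimates give $Df=O(L^{-3}).$ By induction the
same holds for all higher derivatives in $D$ and $\bar D.$

The coefficient of $|t|^{-2}\Theta\wedge dA_t$ in $\Theta^2$ is a constant times
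the determinant of the complex Hessian of $P_{\hyp}$ in $(\xi,\log t),$ divided
by $\pa_\xi\pa_{\bar\xi}P_{\hyp}.$ It is therefore $O(L^{-3}+x^2L^{-4}).$ On a
neck $x\le L_p/2$ and the area form is comparable to $x^{-2}dx\,d\theta.$ The last
two estimates follow.
\end{proof}

\begin{lemma}\label{L:base}
There is a continuous positive form $\omega_B$ of area one, smooth off $\cD,$
which satisfies \eqref{base} in the sense of currents. Near a critical value
$\omega_B=e^{b}dA_t,$ where $t\pa_tb=O(L^{-2})$ with all derivatives in $\log t.$
The first positive eigenvalue $\lambda_1$ of $u\mapsto-\ddb u/\omega_B$ satisfies
$\lambda_1>\lambda.$
\end{lemma}

\begin{proof}
Let $\omega_0$ have constant curvature and area one, and write
$\alpha=\bar\alpha\omega_0+\ddb f.$ By Lemma~\ref{L:hyp},
\[
|\pa_tf|\lesssim1+\int|t-t'|^{-1}\alpha(t')\lesssim|t|^{-1}L^{-2},
\]
so $f$ is continuous. On $H^1(B)/\bbR$ minimize
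\[
\tfrac14\int|\nabla u|^2\omega_0+\lambda\int u\,\omega_0
-\lambda\log\int e^{u-f}\omega_0.
\]
For $\lambda\le0$ this is coercive by Jensen's inequality. If $\lambda>0,$ then
$B$ is a sphere and $\lambda<4\pi.$ Coercivity then follows from Moser's
inequality \cite{Mos},
$\log\int e^u\omega_0\le\frac1{16\pi}\int|\nabla u|^2\omega_0+\int u\,\omega_0+C.$
Normalize a minimizer so that $\omega_B=e^{u-f}\omega_0$ has area one. It
satisfies $\ddb u=\lambda(\omega_0-\omega_B),$ which is \eqref{base}, and
$u\in W^{2,p}\subset C^1$ for large $p.$ This gives the bound on $t\pa_tb.$ The
higher derivatives follow from elliptic estimates in $\log t.$

Let $v\in W^{2,p}$ be a first eigenfunction. For a smooth area form $\omega'$ the
Bochner formula gives
\[
\int\Big(\frac{\ddb v}{\omega'}\Big)^2\omega'\ge
\int\frac{i\pa v\wedge\bar\pa v}{\omega'}\,\Ric\omega'.
\]
Regularize $u-f$ by the heat kernel of $\omega_0.$ The resulting area forms
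converge uniformly and their Ricci forms converge in $L^1,$ so the inequality
holds for $\omega_B.$ Since $\alpha>0$ almost everywhere, it gives
$\lambda_1^2>\lambda\lambda_1.$
\end{proof}

We fix such an $\omega_B;$ its uniqueness will follow from the Theorem. Near a
critical value put
\[
\tau=\big(re^{b(r^{-1/2})}\big)^{1/2}t.
\]
At each node define $\ell=\ell_p$ by $\tau=e^{\pi/\ell}zw.$ Then
$\ell=\eps(1+O(\eps))$ and $L_p=\pi/\ell-\log|\tau|,$ and the functions of
\S\ref{S:model} are defined on the neck. We call the union of the sets
$\{|\tau|<2\}$ the \emph{inner region} and its complement the \emph{outer
region}. For large $r$ the set $\{|y|\le1,\ |\tau|\le3\}$ is contained in the
neck, and $x\gtrsim1/\eps$ on it. Put $\cB_p=\{\rho\le\frac12\}.$

First we flatten the base. By Lemma~\ref{L:base}, on $|\tau|\le4$ the density of
$r\omega_B-dA_\tau$ is at most $C\eps^2(1+|\log|\tau||),$ and it is $O(\eps^2)$
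with all derivatives away from $\tau=0.$ Its logarithmic potential $\eta$ is
therefore bounded, and is $O(\eps^2)$ with all derivatives on
$\frac12\le|\tau|\le3.$ The form
\[
\omega_b=r\omega_B-\sum_{\cD}\ddb\big(\chi(|\tau|)\eta\big)
\]
is smooth on $B$ and has area $r.$ It equals $dA_\tau$ for $|\tau|\le1$ and
$(1+O(\eps^2))dA_\tau$ for $|\tau|\le3.$ Also $\omega_b/(r\omega_B)\to1$
uniformly.

Next we stop the degeneration of the fibers. Over $|\tau|\le3,$ and outside the
sets $\{|y|\le1\},$ define $P_{\inn}$ by \eqref{Pgr} with $L_p$ replaced by the
constant $\pi/\ell.$ For $x\ge x_0+1$ this is $2\log\ell+h(s_\pm),$ the sign being
that of $y.$ Extend it smoothly over $\{|y|\le1\}$ by
\[
P_{\inn}=2\log\ell+\chi(2|y|)\big(h(y)+\ell\rho\big)
+\big(1-\chi(2|y|)\big)h(s_\pm).
\]
The grafted form is
\begin{equation}\label{graft}
\omega=\omega_b+\ddb P,\qquad
P=\chi(|\tau|)P_{\inn}+\big(1-\chi(|\tau|)\big)P_{\hyp},
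\end{equation}
with $P=P_{\hyp}$ on the whole outer region. It is smooth and lies in $\kappa_r.$
It equals $\omega_{\sh}$ on the outer region and $\omega_\Phi$ on each $\cB_p.$

The average scalar curvature $S_r$ of the class is given by intersection numbers:
\begin{equation}\label{Sr}
1+S_r=\frac{\lambda}{r+\bar\alpha}.
\end{equation}
The equation to be solved is $N(\omega')=0,$ where
\[
N(\omega')=2\Ric\omega'\wedge\omega'-S_r\omega'^2.
\]
Since $K_X=K_{X/B}\otimes K_B,$ the expression $e^PdA_\xi\wedge\omega_b$ is a
smooth volume form on $X.$ Once $\omega$ is known to be positive, we can define a
function $F$ and a closed form $Z$ by
\begin{equation}\label{FZ}
\begin{gathered}
\omega^2=2e^{F+P}dA_\xi\wedge\omega_b,\\
Z=\Ric\omega-S_r\omega-\omega_b=-(1+S_r)\omega+\Ric\omega_b-\ddb F.
\end{gathered}
\end{equation}

We use three weights on $X$:
\[
\sigma=\min(1,\ell+\rho),\qquad W=\eps+\min(1,\eps x)^2,\qquad
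R=1+r^{1/2}\dist(\psi(\cdot),\cD).
\]
Here $\sigma=1$ off the necks, and $R$ is comparable to $1+|\tau|$ near $\cD.$
The notations $O(\cdot)$ and $\|\cdot\|_{k;\gamma}$ now refer to $\omega$ and to
this $\sigma.$ A \emph{standard chart} is a small ball in the coordinates
$(\xi,\tau),$ where away from $\cD$ we take for $\tau$ a coordinate from a finite
atlas of $B$ multiplied by $r^{1/2}.$

\begin{proposition}\label{P:graft}
For large $r$ the form $\omega$ is K\"ahler, and the following hold.
\begin{enumerate}
\item Given $\sigma_0>0,$ each point with $\sigma\ge\sigma_0$ is the center of a
standard chart of fixed radius in which $\omega$ is uniformly positive and
bounded with all derivatives. The chart covers its image at most $C/\eps$ times.
On $\{|y|\le1,\ |\tau|\le3\}$ the form $\omega$ is uniformly equivalent to
$\omega_{\TN}.$
\item $F=O(\eps W\sigma R^{-3/2}),$ and each of $Z,$ $N(\omega)$ and
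$\omega^2-2\omega_b\wedge\omega$ is $O(\eps W\sigma^{-1}R^{-3/2}).$
\item $\int_{X_t}W\omega\lesssim\eps$ for fibers in the outer region, and
$\int_{|\tau|\le3}W\sigma^{-2}\omega^2\lesssim\eps.$
\end{enumerate}
\end{proposition}

\begin{proof}
In the outer region $L\lesssim1/\eps$ and $\pa_\tau=\tau^{-1}t\pa_t.$ By
Lemma~\ref{L:hyp} and its proof, $\omega$ is uniformly close in the standard
charts to the sum of the fiber metric and $\omega_b.$ Near $\cD,$
\[
e^F=\frac{\omega^2}{2\omega_b\wedge\omega}=1+O(L^{-2}|\tau|^{-2}),\qquad
\Ric\omega_b=O(L^{-3}|\tau|^{-2}+r^{-1}).
\]
Away from $\cD$ both error terms are $O(r^{-1}).$ All of them are
$O(\eps^2R^{-3/2}),$ because $L$ is comparable to $1/\eps$ when $R\le r^{1/4},$
and $R^{-1/2}\lesssim\eps^2$ otherwise.

In the inner region take a chart centered at a point with $\sigma\ge\sigma_0.$ On
a neck we may assume that $y\ge0$ at the center. If $|y|\le1$ there, then
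$\rho+y$ is bounded below on the chart, so \eqref{spm} gives $y=s_+ +O(\eps).$
Hence $P_{\inn}=2\log\ell+h(s_+)+O(\eps),$ and the potential of $\omega_{\TN}$ is
$\frac12|\tau|^2+s_+^2+O(\eps).$ On the rest of the neck with $x\ge x_0+1,$ the
weight $P_{\inn}$ is exactly $2\log\ell+h(s_+).$ For $x\le x_0+1$ it differs by
$O(\eps^2)$ from the hyperbolic weight of $X_0.$ On $1\le|\tau|\le2$ we have
$\Gamma(x/L_p)-\Gamma(\ell x/\pi)=O(\eps^3x^2),$ and so
$P_{\hyp}-P_{\inn}=O(\eps W)$ by Lemma~\ref{L:hyp}. In every such chart, then, $P$
is a hyperbolic weight independent of $\tau,$ up to $O(\eps W).$ It follows that
$\omega$ is a product metric up to $O(\eps W),$ and that $F$ and
$\omega^2-2\omega_b\wedge\omega$ are $O(\eps W).$ On $\cB_p,$
Lemma~\ref{L:model} and \eqref{TNfacts} give $F=O(\eps\sigma)$ and
$\omega^2-2\omega_b\wedge\omega=O(\eps/\sigma).$

The centers of all these charts have $x\lesssim1/\eps,$ so (1) is proved. Part
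(2) now follows from \eqref{Sr}, \eqref{FZ} and the identity
\[
N(\omega)=2Z\wedge\omega+(1+S_r)\omega^2-(\omega^2-2\omega_b\wedge\omega).
\]
For (3), outside the $\cB_p$ use
$\int_1^{C/\eps}(\eps+\eps^2x^2)x^{-2}dx\lesssim\eps.$ On $\cB_p$ the volume form
pushes forward to a measure comparable to $\eps\sigma\rho\,d\rho.$
\end{proof}

\section{Bounds on the linearized operator}\label{S:bounds}

The derivative of $\varphi\mapsto N(\omega+\ddb\varphi)$ at $0$ is $-\cL,$ where
\[
\cL\varphi=(\Delta^2\varphi)\,\omega^2-2(\omega_b+Z)\wedge\ddb\varphi.
\]
Write $\|\cdot\|$ for the norm in $L^2(X,\omega^2).$ By Stokes' theorem
$\|\ddb\varphi\|=\|\Delta\varphi\|.$ Define the energy norm, and its dual on
$4$-forms of integral zero, by
\[
\|\varphi\|_E^2=\|\Delta\varphi\|^2
+2\int_Xi\pa\varphi\wedge\bar\pa\varphi\wedge\omega_b,\qquad
\|f\|_{E'}=\sup_{\|v\|_E=1}\Big|\int_Xvf\Big|.
\]
The second term of the energy involves only derivatives along the fibers.

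Fix $k\ge1$ and $0<\delta<\frac12.$ Let $\cX=C^{k+4,1/2}(X)/\bbR,$ and let $\cY$
be the space of $4$-forms of class $C^{k,1/2}$ with integral zero. Give them the
norms
\[
\|\varphi\|_{\cX}=\eps^{-1/2}\|\varphi\|_E+\|\ddb\varphi\|_{k+2;-\delta},\qquad
\|f\|_{\cY}=\eps^{-1/2}\|f\|_{E'}+\|f\|_{k;-2-\delta}.
\]
For each node put $Y_p=\chi(5\rho)Y$ and $\mu_p=Y_p\Phi.$ Both are supported in
$\cB_p.$

\begin{proposition}\label{P:linear}
For large $r$ there is a linear map $\cG:\cY\to\bbR^{\cN}\times\cX,$ bounded
independently of $r,$ such that $(c,\varphi)=\cG f$ satisfies
\[
\cL\Big(\varphi-\sum_pc_p\mu_p\Big)=f.
\]
\end{proposition}

We begin by splitting off the part of a function which comes from the base. Fix
a smooth closed real $(1,1)$-form $\gamma$ with integral one on the fibers and
vanishing on the coordinate polydiscs $\{|z|,|w|<e^{-x_0}\}.$ One may take
$A^{-1}\ddb P'$ for a smooth weight $P'$ which is constant there. On the support
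of $\gamma$ the map $\psi$ is a submersion and $\omega$ dominates a fixed metric,
so $|\gamma|_\omega\le C.$ Put
\[
\varphi_B=\psi_*(\varphi\gamma),\qquad\varphi_\perp=\varphi-\varphi_B.
\]

\begin{lemma}\label{L:split}
Each of
\[
\|\ddb\varphi_B\|_{L^2(B,\omega_b)},\quad\|\ddb\varphi_B\|,\quad
\|W^{1/2}\sigma^{-1}\varphi_\perp\|,\quad\|\nabla\varphi_\perp\|_{L^2(\cB_p)}
\]
is at most $C\|\varphi\|_E.$ In particular
$\|\varphi_\perp\|\lesssim\eps^{-1/2}\|\varphi\|_E$ and
$\|\varphi_\perp Z\|\lesssim\eps\|\varphi\|_E.$
\end{lemma}

\begin{proof}
Since $\gamma$ is closed, $\ddb\varphi_B=\psi_*(\ddb\varphi\wedge\gamma).$ The
Cauchy--Schwarz inequality on the fibers gives the first bound. The trace of
$\omega_b$ is bounded, so
$|\omega_b|_\omega^2\,\omega^2\lesssim\omega_b\wedge\omega,$ and the right side
pushes forward to $A\omega_b.$ This gives the second bound. Hence also
$\|\ddb\varphi_\perp\|\lesssim\|\varphi\|_E.$

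Let $X_t$ be a fiber in the outer region and let $I_t$ be the Dirichlet integral
of $\varphi$ on it. Conformally, $X_t$ consists of boundedly many thick pieces,
from a compact family, joined by flat cylinders of circumference $2\pi$ and
length at most $C/\eps.$ Use the Poincar\'e and trace inequalities on the pieces,
and Cauchy--Schwarz along the cylinders. They show that the means of
$\varphi_\perp$ over the pieces differ by at most $C(I_t/\eps)^{1/2}.$ Since
$\int_{X_t}\varphi_\perp\gamma=0,$ the means themselves satisfy this bound. It
follows that the integral of $\varphi_\perp^2$ over the thick part, and that of
$\varphi_\perp^2d\theta$ over any circle of a cylinder, are at most $CI_t/\eps.$
By Proposition~\ref{P:graft}(3),
\[
\int_{X_t}W\varphi_\perp^2\,\omega\lesssim I_t.
\]
Integration against $\omega_b$ proves the third bound on the outer region.

For a function $u$ on a disc one has
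\[
\int_{|\tau|\le2}u^2dA_\tau\lesssim\int_{2\le|\tau|\le3}u^2dA_\tau
+\int_{|\tau|\le3}|\pa_\tau\pa_{\bar\tau}u|^2dA_\tau.
\]
Apply this to $\varphi_\perp$ on the holomorphic discs on which the fiber
coordinate is constant, using $z$ where $y\ge\frac12,$ $w$ where
$y\le-\frac12,$ and $\xi$ in the thick part. By \eqref{spm} the discs in the
necks stay in $\{|y|\ge\frac14\}.$ Along all these discs $W$ is comparable to a
constant and $\omega$ is uniformly equivalent to a product. Integrating over the
discs extends the third bound to the complement of the sets
$\{|y|\le\frac12,\ |\tau|\le2\}.$

Finally let $\zeta=\chi(2|y|)\chi(|\tau|-1).$ On its support $W$ is comparable to
$1$ and $\omega$ to $\omega_{\TN}.$ By the Hardy inequality of Lemma~\ref{L:TN},
\[
\|\zeta\varphi_\perp/\sigma\|^2\lesssim\|\nabla(\zeta\varphi_\perp)\|^2
\le\|\varphi_\perp\nabla\zeta\|^2
+2\|\zeta\varphi_\perp\|\,\|\Delta\varphi_\perp\|.
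\]
The first term on the right has already been estimated, and $\sigma\le1.$ This
completes the third bound and gives the fourth.
\end{proof}

\begin{lemma}\label{L:coercive}
For large $r,$ $\ \int_X\varphi\,\cL\varphi\gtrsim\|\varphi\|_E^2.$
\end{lemma}

\begin{proof}
Normalize so that $\|\varphi\|_E=1$ and $\int\varphi_B\omega_B=0,$ and put
$I=\int_Bi\pa\varphi_B\wedge\bar\pa\varphi_B.$ The form $Z$ is closed and has
integral $-(1+S_r)A$ on each fiber. By Stokes' theorem and Lemma~\ref{L:split},
\begin{equation}\label{quad}
\begin{aligned}
\int\varphi\,\cL\varphi
&=1+2\int i\pa\varphi_B\wedge\bar\pa\varphi_B\wedge Z
-2\int\varphi_\perp\,\ddb(2\varphi_B+\varphi_\perp)\wedge Z\\
&=1-\frac{2\lambda AI}{r+\bar\alpha}+O(\eps).
\end{aligned}
\end{equation}
This settles the case $\lambda\le0.$

Suppose $\lambda>0.$ Lemma~\ref{L:split} gives
$\|\ddb\varphi_B\|^2_{L^2(B,\omega_B)}\lesssim r,$ and hence
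$I+\sup\varphi_B^2\lesssim r.$ By Proposition~\ref{P:graft} the total variation
of $\omega^2-2\omega_b\wedge\omega$ is at most $Cr^{1/4}.$ Therefore
\[
\|\varphi_B\|^2=2A\int_B\varphi_B^2\,\omega_b+o(r^2)
\le\frac{2ArI}{\lambda_1}+o(r^2).
\]
On the other hand
\begin{align*}
AI=-\int\varphi_B\,\ddb\varphi_B\wedge\omega
&=-\tfrac12\int\varphi_B(\Delta\varphi)\,\omega^2
+\int\varphi_\perp\,\ddb\varphi_B\wedge\omega\\
&\le\tfrac12\|\varphi_B\|+C\eps^{-1/2}.
\end{align*}
Together these give $AI/r\le1/(2\lambda_1)+o(1),$ uniformly in $\varphi.$ So
\eqref{quad} is at least $1-\lambda/\lambda_1-o(1),$ and $\lambda<\lambda_1$ by
Lemma~\ref{L:base}.
\end{proof}

Near a critical value let $H(\tau)$ be the harmonic function on $|\tau|\le3$ with
the same boundary values as $\varphi_B,$ and put $\tilde\varphi=\varphi-H.$ Then
$\ddb\tilde\varphi=\ddb\varphi.$ The Green function of the disc is uniformly
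square integrable, so $|\varphi_B-H|\lesssim\|\varphi\|_E.$ By
Lemma~\ref{L:split},
\begin{equation}\label{tildeL2}
\|\tilde\varphi\|_{L^2(\rho\le1)}\lesssim\|\varphi\|_E.
\end{equation}
Pulling back to a standard chart increases $L^2$ norms by a factor of at most
$C\eps^{-1/2}.$ Elliptic estimates for $\Delta$ therefore give
\begin{equation}\label{tilde}
\|\tilde\varphi\|_{C^{k+4,1/2}(\sigma_0\le\rho\le1/2)}\le
C_{\sigma_0}\big(\eps^{-1/2}\|\varphi\|_E
+\|\ddb\varphi\|_{C^{k+2,1/2}(\sigma\ge\sigma_0/2)}\big).
\end{equation}

\begin{proof}[Proof of Proposition~\ref{P:linear}]
Let $\|f\|_{\cY}=1.$ The operator $\cL$ is elliptic and symmetric. By
Lemma~\ref{L:coercive} there is a unique $u\in\cX$ with $\cL u=f,$ and
$\|u\|_E\lesssim\eps^{1/2}.$

Let $\sigma_0$ be a small constant, to be chosen. In a standard chart centered in
$\{\sigma\ge\sigma_0/2\}$ the closed form $\ddb u$ has bounded $L^2$ norm. On a
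smaller ball it therefore has a potential with bounded $L^2$ norm. This potential
solves the same equation as $u,$ because $\cL u$ depends only on $\ddb u.$ The
Schauder estimates give
\begin{equation}\label{away}
\|\ddb u\|_{C^{k+2,1/2}(\sigma\ge\sigma_0/2)}\le C_{\sigma_0}.
\end{equation}

At a node regard $u_1=\chi(\rho/\sigma_0)\tilde u$ as a function on Taub--NUT
space, and write $\cL'=\cL/\omega^2.$ By \eqref{tilde} and \eqref{away},
$\|\cL'u_1\|_{k;-2-\delta}\le C_{\sigma_0}.$ Put
$M=\|\Delta_{\TN}^2u_1\|_{k;-2-\delta}.$ Apply Lemma~\ref{L:TN} first to
$\Delta_{\TN}u_1$ and then to $u_1.$ It gives an affine function $a$ with
\[
\|u_1-a\|_{k+4;2-\delta}\le CM,
\]
where $C$ does not depend on $\sigma_0.$ Since $u_1=0$ on $\{1\le\rho\le2\},$ the
coefficients of $a$ are at most $CM.$ Let $a_y$ be the coefficient of $y.$ The
rest of $a$ is pluriharmonic, and $\Delta_{\TN}y=0.$ So on $\{\rho\le2\sigma_0\},$
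\[
\Delta_{\TN}^2u_1=\cL'u_1-(\cL'-\Delta_{\TN}^2)(u_1-a)-a_y\cL'y.
\]
Here $\omega=\omega_{\TN}+O(\sigma^2)$ and $\omega_b+Z=O(1),$ so the second term
has norm at most $C\sigma_0^2M.$ Also $\ddb y=O(\eps/\sigma^2)$ and
$\Delta y=O(\eps),$ so $\cL'y=O(\eps/\sigma^2).$ Thus
\[
M\le C_{\sigma_0}+C(\sigma_0^2+\eps)M.
\]
Fixing $\sigma_0$ small, we conclude that $M$ is bounded.

Set $c_p=-a_y/2$ and $\varphi=u+\sum c_p\mu_p.$ These depend linearly on $f.$ On
$\{\rho\le\sigma_0\},$
\[
\ddb\varphi=\ddb(u_1-a)+c_p\,\ddb(Y\Phi-2y).
\]
With \eqref{moment} and \eqref{away} this bounds $\|\ddb\varphi\|_{k+2;-\delta}.$
Finally $d\mu_p=O(1)$ and $\ddb\mu_p=O(1+\eps/\sigma^2).$ Integration over
$\cB_p$ gives $\|\mu_p\|_E\lesssim\eps^{1/2},$ so $\|\varphi\|_{\cX}$ is bounded.
\end{proof}

\section{The error in the dual norm}\label{S:error}

A function of energy one can be as large as $r^{1/2},$ so the pointwise bound on
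$N(\omega)$ does not control its dual norm. The necessary cancellation comes from
the equation on the base.

\begin{proposition}\label{P:error}
The form $N(\omega)$ and its Lie derivatives $N_p$ along the $Y_p$ satisfy
$\|N(\omega)\|_{\cY}+\|N_p\|_{\cY}\lesssim\eps.$
\end{proposition}

\begin{proof}
These forms have integral zero. The H\"older bounds follow from
Proposition~\ref{P:graft}(2), since $Y_p=O(1).$ Let $\|v\|_E=1.$ As $Y_p$ is
tangent to the fibers,
\[
\Big|\int vN_p\Big|=\Big|\int(Y_pv_\perp)N(\omega)\Big|
\lesssim\|\nabla v_\perp\|_{L^2(\cB_p)}\|\eps/\sigma\|_{L^2(\cB_p)}
\lesssim\eps^{3/2}.
\]
By Lemma~\ref{L:split} and Proposition~\ref{P:graft},
\[
\Big|\int v_\perp N(\omega)\Big|\lesssim
\eps\,\|W^{1/2}\sigma^{-1}v_\perp\|\Big(\int WR^{-3}\omega^2\Big)^{1/2}
\lesssim\eps^{3/2}.
\]
To treat $v_B$ it suffices, by Lemma~\ref{L:split}, to find a function $m$ on $B$
with
\begin{equation}\label{m}
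\psi_*N(\omega)=\ddb m,\qquad\|m\|_{L^2(B,\omega_b)}\lesssim\eps^2.
\end{equation}

Over $B\setminus\cD$ we have $\omega=\omega_{\sh}+\ddb u,$ where
$u=P-P_{\hyp}-\sum\chi(|\tau|)\eta.$ We also have
$\Ric\omega=\Ric\omega_B-\Theta-\ddb F',$ where
\[
F'=\log\frac{\omega^2}{2r\Theta\wedge\omega_B}
=F+P-P_{\hyp}+\log\frac{\omega_b}{r\omega_B}.
\]
Hence $N(\omega)=\Xi+\ddb\Upsilon,$ with
\begin{align*}
\Xi&=2(\Ric\omega_B-\Theta)\wedge\omega_{\sh}-S_r\omega_{\sh}^2,\\
\Upsilon&=u\big(2\Ric\omega_B-2\Theta-S_r(\omega+\omega_{\sh})\big)-2F'\omega.
\end{align*}
By \eqref{base} and \eqref{Sr},
\[
\psi_*\Xi=2A(1+S_r)(\bar\alpha\omega_B-\alpha)=\ddb m_0,
\]
where $m_0$ is continuous and $|m_0|\lesssim r^{-1}.$ Put $m=m_0+\psi_*\Upsilon.$
Then the equation in \eqref{m} holds off $\cD.$

For fixed $r$ the weight $P$ is smooth, and $P_{\hyp}+2\log x$ is bounded on the
necks. So $u,$ $F'$ and hence $m$ are bounded by $C_r\log L$ as $t\to0.$ Multiply
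a test function by $\chi(L/j)$ and let $j\to\infty.$ The terms in which the cutoff
is differentiated are at most $C_rj^{-1}\log j,$ and the finite measure
$\psi_*N(\omega)$ has no atoms. Thus the equation in \eqref{m} holds on all of
$B.$

In the outer region $u=0$ and $F'=F,$ so $|m|\lesssim\eps^2R^{-3/2}$ by
Proposition~\ref{P:graft}. This has $L^2$ norm at most $C\eps^2.$ On a disc
$|\tau|\le3,$ the boundary values of $m$ and the total variation of
$\psi_*N(\omega)$ are both at most $C\eps^2.$ Green's formula gives the same bound
for the $L^2$ norm of $m$ there.
\end{proof}

\section{Solution of the curvature equation}\label{S:solve}

For small $c\in\bbR^{\cN}$ let $\Psi_c$ be the time-one flow of $\sum c_pY_p.$ It
preserves each fiber, fixes the nodes and is the identity outside the $\cB_p.$
Let $g_\omega$ be the Riemannian metric of the grafted form \eqref{graft}.

\begin{proposition}\label{P:main}
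Let $k\ge1$ and $0<\delta<\frac12.$ For large $r$ there are a cscK metric $g_r$
with K\"ahler class $\kappa_r$ and a vector $c$ such that
\[
|c|+\|\Psi_c^*g_r-g_\omega\|_{k+2;-\delta}\lesssim\eps.
\]
\end{proposition}

\noindent Since $\sigma\gtrsim\eps,$ the relative error is at most
$C\eps^{1-\delta}$ everywhere on $X.$

\begin{proof}
We work on the ball $|c|+\|\varphi\|_{\cX}\le C_0\eps,$ with $C_0$ a large
constant.

First take $c=0.$ Put $\beta=\ddb\varphi$ and
$f_\beta=\log((\omega+\beta)^2/\omega^2).$ Then
\begin{gather*}
N(\omega+\beta)=N(\omega)-\cL\varphi+Q(\varphi),\\
Q(\varphi)=-2\ddb\big[(f_\beta-\Delta\varphi)\omega+f_\beta\beta\big]-S_r\beta^2.
\end{gather*}
On our ball $\|\beta\|_{k+2;0}\lesssim\eps^{1-\delta}.$ The expression in square
brackets is a smooth function of $\beta$ vanishing to second order. So $Q$ has
Lipschitz constant at most $C\eps^{1-\delta}$ for the H\"older part of the norm.
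The same holds for the dual norm of its first term, after moving $\ddb$ onto the
test function. For the last term write
$\beta_1^2-\beta_2^2=\ddb\varphi'\wedge\beta',$ where
$\varphi'=\varphi_1-\varphi_2$ and $\beta'=\beta_1+\beta_2.$ The form $\beta'$ is
exact, so its integral over each fiber vanishes. Hence
\[
\int v\,\ddb\varphi'\wedge\beta'=\int v_\perp\,\ddb\varphi'\wedge\beta'
+\int\varphi'_\perp\,\ddb v_B\wedge\beta'.
\]
By Lemma~\ref{L:split} this is at most
$C\eps^{1/2-\delta}\|v\|_E\|\varphi'\|_E.$ Thus $Q$ has Lipschitz constant at
most $C\eps^{1/2-\delta}$ as a map into $\cY.$

Now translate the instantons, by setting
\[
\omega_{c,\varphi}=\omega
+\sum_p\ddb\big[\chi(5\rho)(\Phi\circ T_{-c_p}-\Phi)\big]
+\ddb(\varphi\circ\Psi_c^{-1})\in\kappa_r.
\]
On $\{\rho\le\frac16\}$ the map $\Psi_c=T_{c_p}$ is holomorphic and
$\Psi_c^*\omega_{c,\varphi}=\omega+\beta.$ The same identity holds outside the
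sets $\{\rho\le\frac25\}.$ Therefore
\[
\cR(c,\varphi)=\Psi_c^*N(\omega_{c,\varphi})-N(\omega+\beta)
\]
is supported in the shells $\{\frac16\le\rho\le\frac25\}.$ There $Y_p$ and $\Phi$
are bounded with all derivatives in the standard charts. Since $\Psi_c$ preserves
$\tau,$ we may replace $\varphi$ by $\tilde\varphi,$ which is controlled by
\eqref{tilde}. It follows that $\omega_{c,\varphi}$ is positive. It also follows
that $\cR$ is a smooth function of $c$ and of the $4$-jet of $\tilde\varphi,$ with
uniform bounds, and that it vanishes for $c=0.$ Differentiation at the origin
gives
\[
\cR(c,\varphi)=\sum_pc_p(\cL\mu_p+N_p)+\cR_2(c,\varphi),
\]
where on our ball $\cR_2$ has Lipschitz constant at most $C\eps$ as a map into
$C^{k,1/2}$ forms supported in the shells.

To control the dual norm of $\cR_2,$ note that $\omega_{c,\varphi}$ and
$\omega+\beta$ differ by $\ddb$ of a function compactly supported in the interior
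of the $\cB_p.$ So their images under $N$ differ by $\ddb$ of a form with such
support. As $\Psi_c$ preserves $\tau,$ it follows that $\int_{\cB_p}H\cR=0$ for
every harmonic function $H(\tau).$ The same then holds for $\cR_2.$ If $f$ is any
form supported in the shells with this property, then by \eqref{tildeL2}
\[
\Big|\int vf\Big|=\Big|\int\tilde vf\Big|\lesssim\eps^{1/2}\|v\|_E\sup|f|,
\]
because $\cB_p$ has volume at most $C\eps.$ Hence $\cR_2$ has Lipschitz constant
at most $C\eps$ as a map into $\cY.$

We have shown that
\[
\Psi_c^*N(\omega_{c,\varphi})=-\cL\Big(\varphi-\sum c_p\mu_p\Big)
+N(\omega)+\sum c_pN_p+Q(\varphi)+\cR_2(c,\varphi).
\]
By Propositions \ref{P:linear} and \ref{P:error}, for suitable $C_0$ and large $r$
the map
\[
(c,\varphi)\longmapsto
\cG\Big(N(\omega)+\sum c_pN_p+Q(\varphi)+\cR_2(c,\varphi)\Big)
\]
is a contraction of our ball into itself. At its fixed point
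$N(\omega_{c,\varphi})=0,$ and $\omega_r=\omega_{c,\varphi}$ is smooth by elliptic
regularity. Off the shells $\Psi_c^*g_r$ is the metric of $\omega+\beta,$ and on
them it differs from that metric by $O(|c|)$ in $C^{k+2,1/2}.$ This gives the
estimate.
\end{proof}

Differentiating this estimate twice bounds the Ricci curvature only by
$\eps^{-1-\delta}.$ The equation gives more.

\begin{lemma}\label{L:Ricci}
The Ricci curvature of $g_r$ is bounded independently of $r.$
\end{lemma}

\begin{proof}
The Ricci form of $\omega$ is bounded, so it suffices to work on
$\{\rho\le\sigma_0\}$ for some fixed small $\sigma_0.$ On $\{\rho\le\frac16\}$ let
$\omega'=T_{c_p}^*\omega_r=\omega_\Phi+\beta,$ with Laplacian $\Delta',$ and put
\[
h_1=h(y)+\tfrac12\ell\rho,\qquad U=\log(\omega'^2/\omega_{\TN}^2)-h_1.
\]
Then $\Ric\omega'=-\ddb h_1-\ddb U,$ and $\ddb h_1=O(1).$ Taking the trace gives
$\Delta'U=-S_r-\Delta'h_1.$ By Lemma~\ref{L:model}, \eqref{Sr} and
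Proposition~\ref{P:main},
\[
\|U\|_{2;-\delta}+\|\Delta'U\|_{0;-\delta}\lesssim\eps.
\]

Let $U_1=\chi(\rho/\sigma_0)U$ and $M=\|\Delta_{\TN}U_1\|_{0;-2\delta}.$ By
Lemma~\ref{L:TN} there is an affine function $a$ with
$\|U_1-a\|_{2;2-2\delta}\le CM,$ and as before its coefficients are at most $CM.$
On $\{\rho\le2\sigma_0\}$ we have
\[
\Delta_{\TN}U_1=\Delta'U_1-(\Delta'-\Delta_{\TN})(U_1-a)-a_y\Delta'y.
\]
The operator $\Delta'-\Delta_{\TN}$ is the contraction of $\ddb$ with a tensor of
size $\sigma^2+\eps\sigma^{-\delta}.$ In particular $\Delta'y$ has size
$\eps+\eps^2\sigma^{-2-\delta},$ so
$\|\Delta'y\|_{0;-2\delta}\lesssim\eps^\delta.$ Thus
\[
M\le C_{\sigma_0}\eps+C(\sigma_0^2+\eps^\delta)M,
\]
and $M\lesssim\eps$ once $\sigma_0$ is fixed small. On $\{\rho\le\sigma_0\}$ it
follows that
\[
|\ddb U|\le|\ddb(U_1-a)|+|a_y|\,|\ddb y|
\lesssim\eps\sigma^{-2\delta}+\eps^2\sigma^{-2}\lesssim1.\qedhere
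\]
\end{proof}

\begin{proof}[Proof of the Theorem]
A holomorphic vector field on $X$ descends to $B.$ Its projection vanishes since
the moduli map is not constant, and then the field vanishes since $g\ge2.$ Any two
cscK metrics in one class differ by an element of the identity component of the
automorphism group \cite{BB}. So $\omega_r$ is unique, and in particular it does
not depend on the choice of $k$ and $\delta$ in Proposition~\ref{P:main}.

On the outer region $\omega=\omega_{\sh},$ $\sigma=1$ and $\Psi_c$ is the
identity. This gives the estimate in (1). On that region $\psi$ is a Riemannian
submersion to $r\omega_B$ up to a factor $1+O(\eps).$ Its fibers, and the
components of the inner region, have diameter at most $C\log(1/\eps).$ The
Gromov--Hausdorff convergence follows.

Near a compact subset of $\Sigma,$ and for bounded $\tau,$ the weight $P$
converges smoothly in the coordinates $(\xi,\tau)$ to the hyperbolic weight of
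$X_0,$ and $\omega_b$ converges to $dA_\tau.$ With Proposition~\ref{P:main} this
gives (2).

On $\cB_p$ the metric $\Psi_c^*g_r$ differs from the Taub--NUT metric with
parameter $\ell=\eps(1+O(\eps))$ by a tensor whose $j$th derivative is at most
$C\sigma^{-j}(\sigma^2+\eps\sigma^{-\delta}),$ for $j\le k+2.$ Since $k$ is
arbitrary, this gives (3). It also shows that the norms of the two curvature
tensors differ by at most $C\eps^{-1-\delta}.$ Outside the $\cB_p$ the curvature
of $g_r$ is bounded. By \eqref{TNfacts}, therefore,
\[
\max_X|\Rm(g_r)|=8\sqrt6\,\eps^{-2}+O(\eps^{-1-\delta}).
\]
Together with Lemma~\ref{L:Ricci} this is (4).
\end{proof}

\end{document}
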